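\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[a4paper,margin=0.9in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\card}{\operatorname{card}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\title[Fatou sets of small dimension]{Bounded quasiregular mappings with Fatou sets of arbitrarily small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
For every $n\ge3$ and every sufficiently large $K$, we construct a bounded $K$-quasiregular mapping of the unit ball in $\R^n$ whose radial limits exist only on a set of Hausdorff dimension at most $K^{-c}$, where $c=c(n)>0$. Thus Fatou's theorem fails in space, and it cannot be replaced by a positive lower bound for the dimension that is independent of the distortion. We also show that every Lipschitz mapping of the sphere into $\R^n$ is the nontangential limit of a nonconstant bounded $K$-quasiregular mapping outside a set of dimension at most $K^{-c}$.

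The main tool is a Zorich map which can be joined to the identity on one side and freed of its branch set on the other.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Write $B$ for the open unit ball of $\R^n$. A continuous mapping $f\in W^{1,n}_{\mathrm{loc}}(B,\R^n)$ is called $K$-quasiregular when
\begin{equation}\label{eq:distortion}
 |Df|^n\le KJ_f\quad\text{almost everywhere},
\end{equation}
where $|\cdot|$ denotes the operator norm and $J_f$ the Jacobian determinant. The \emph{Fatou set} of a bounded mapping $f$ is
\[
 \mathcal F(f)=\Bigl\{\omega\in\partial B:\lim_{r\uparrow1}f(r\omega)\text{ exists}\Bigr\}.
\]

For a bounded analytic function in the disk, this set has full measure by Fatou's theorem. For planar quasiregular mappings it can be very small, because one may precompose with a quasiconformal mapping whose boundary correspondence is highly singular; see Beurling and Ahlfors~\cite{BA} and Tukia~\cite{Tukia}. This method is unavailable for $n\ge3$, where quasiconformal self-maps of the ball preserve the null sets of the sphere. It is a long-standing question whether bounded quasiregular mappings in these dimensions have radial limits almost everywhere and, if not, how small $\mathcal F(f)$ can be; see~\cite[Section~8.4]{Martin} and~\cite[Section~9]{DPT}.

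Martio and Rickman~\cite{MR} obtained limits almost everywhere under a growth condition, and Rajala~\cite{Rajala} proved that quasiregular local homeomorphisms in space have some radial limits. In the opposite direction, Martio and Srebro~\cite{MS} and Heinonen and Rickman~\cite{HR} found bounded mappings for which the \emph{complement} of $\mathcal F(f)$ contains a set of dimension arbitrarily close to $n-1$. Pankka and Wu~\cite[Section~18]{PW} extended the three-dimensional construction of~\cite{HR} to all dimensions. These results leave open the possibility that $\mathcal F(f)$ always has full measure.

Our first theorem shows that the Fatou set itself can have dimension arbitrarily close to zero.

\begin{theorem}\label{thm:fatou}
For every $n\ge3$ there are $c>0$ and $K_0\ge1$ with the following property. If $K\ge K_0$, there is a $K$-quasiregular mapping $f:B\to B$ such that
\[
 \dimH\mathcal F(f)\le K^{-c}.
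\]
\end{theorem}

The same construction can be used to force convergence to prescribed values.

\begin{theorem}\label{thm:values}
Let $n\ge3$. The constants in Theorem~\ref{thm:fatou} can be chosen so that the following also holds. For every $K\ge K_0$ and every Lipschitz mapping $\varphi:\partial B\to\R^n$, there are a nonconstant bounded $K$-quasiregular mapping $f:B\to\R^n$ and a set $E\subset\partial B$, with $\dimH E\le K^{-c}$, such that $f$ has nontangential limit $\varphi(\omega)$ at every $\omega\in\partial B\setminus E$.
\end{theorem}

The choice $\varphi=0$ shows that boundary uniqueness fails in an equally strong sense: a nonconstant bounded quasiregular mapping can tend to zero outside a set of arbitrarily small dimension.

We build both mappings in a half-space, one thin layer at a time. Each layer adds a rapid oscillation which moves most boundary points in a chosen direction. This general scheme goes back to Wolff's counterexample to Fatou's theorem for $p$-harmonic functions~\cite{Wolff}. A sum of quasiregular mappings need not be quasiregular, so each oscillation has to be started by an interpolation between the identity and the identity plus a Zorich map~\cite{Zorich}. In dimension three such an interpolation is due to Nicks and Sixsmith~\cite{NS}; we give one in every dimension. The Zorich map then amplifies the oscillation at little cost in distortion, as it does in Mayer's power maps~\cite{Mayer} and in the poles of Das~\cite[Proposition~4.1]{Das}.

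Two further points are needed to reach small dimension. First, the next layer must be attached along the \emph{whole} boundary of the previous one, since leaving out the branch set or the walls of a grid would leave too large a set untreated. We therefore make the branch set of the Zorich map turn back, so that each layer ends in an immersed hypersurface. Second, we confine the points which are not moved to boundedly many disjoint balls in each period cell. A radial stretching shrinks these balls by a factor exponential in its distortion, whereas all the other losses are polynomial.

Section~\ref{sec:models} introduces the model mappings. Section~\ref{sec:layer} constructs a single layer, and Section~\ref{sec:boundary} contains the proofs of both theorems. The required Zorich map is constructed in Appendix~\ref{app:zorich}.

\section{Local estimates and model mappings}\label{sec:models}

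Put $m=n-1$, and write points of $\R^n$ as $(x,t)$ with $x\in\R^m$. \emph{Periodic} means $2\pi$-periodic in each coordinate of $x$. Unless we say otherwise, the positive constants $c,C$, and those implicit in $O(\cdot)$, depend only on $n$. They may differ at each occurrence.

\subsection{Bounded length distortion}

We call a mapping between sets of the same dimension \emph{locally BLD} if it is locally Lipschitz and its Jacobian is locally essentially bounded below by a positive constant; compare~\cite{MV}. By the area formula, preimages of null sets under such mappings are null. Hence the chain rule holds almost everywhere, and the class is closed under composition. It is also closed under continuous gluing along a smooth hypersurface. A smooth locally BLD mapping is a local diffeomorphism.

On matrices of positive determinant, the distortion $|X|^n/\det X$ is submultiplicative and is at most $(|X||X^{-1}|)^n$. Moreover, if $|X^{-1}||Y|\le1/2$, then
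\begin{equation}\label{eq:perturb}
 |X+Y|\le2|X|,\qquad \det(X+Y)\ge2^{-n}\det X.
\end{equation}

\subsection{A Zorich map and two modifications}

The following proposition is proved in Appendix~\ref{app:zorich}.

\begin{proposition}\label{prop:model}
There are locally Lipschitz periodic mappings
\[
 h:\R^m\to\R^n\setminus\{0\},\quad
 P:\R^m\times[0,\infty)\to\R^n,\quad
 Z:\R^m\times(0,\infty)\to\R^n\setminus\{0\}
\]
with the following properties.
\begin{enumerate}
\item[(a)] The mapping $(x,t)\mapsto th(x)$ is locally BLD for $t>0$. Equivalently, $\det(Dh,h)\ge c$ almost everywhere.
\item[(b)] The mapping $(x,t)\mapsto(x,0)+P(x,t)$ is locally BLD. Also $P(x,t)=(0,t)$ for all small $t$, and $P(x,t)=th(x)$ for all large $t$.
\item[(c)] The mapping $Z$ is locally BLD, equals $th(x)$ for all small $t$, and is smooth near $\R^m\times\{1\}$.
\item[(d)] If $p=Z(\cdot,1)$, the fibres of $p/|p|$ on the torus $\R^m/2\pi\mathbb Z^m$ have bounded cardinality.
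\end{enumerate}
\end{proposition}

We fix these mappings from now on. By (c), $p$ is a smooth periodic immersion.

\subsection{Translation away from a ray}

Let $0<\alpha<1$, and choose a smooth nondecreasing function $\beta:[0,\infty)\to[0,1]$ which is zero on $[0,\alpha]$ and one on $[2\alpha,\infty)$. For $w,W\in\R^n$, set
\[
 \Theta(w,W)=\beta\bigl(|w||W|+\langle w,W\rangle\bigr),\qquad
 \Pi_W(w)=w+\Theta(w,W)W.
\]
These are smooth functions of $(w,W)$, since $\Theta=0$ when $|w||W|\le\alpha/2$. The mapping $\Pi_W$ translates by $W$, except near the ray from the origin in the direction $-W$. The next lemma fixes $\alpha$ and locates the part of $p$ which is not translated.

\begin{lemma}\label{lem:balls}
There is $\alpha=\alpha(n)$ such that the following holds. If $W:\R^m\to\R^n$ is $\alpha$-Lipschitz, there are pairwise disjoint balls $B_i\subset\R^m$, with radii in $[c,1/2]$, such that
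\[
 X:=\{x:|W(x)|\ge1,\ \Theta(p(x),W(x))<1\}\subset\bigcup_i\tfrac12B_i.
\]
\end{lemma}

\begin{proof}
Write $\hat u=u/|u|$, and tile $\R^m$ by period cubes $Q$. On $X$ we have
\[
 |\hat p+\hat W|^2=2\bigl(1+\langle\hat p,\hat W\rangle\bigr)\le C\alpha.
\]
The oscillation of $\hat W$ on $X\cap Q$ is at most $C\alpha$. Hence $\hat p(X\cap Q)$ has diameter at most $C\sqrt\alpha$.

Let $0<\rho_0<1$. By compactness of the torus, each $\xi\in\partial B$ has a neighborhood whose preimage under $\hat p$ lies within distance $\rho_0$ of $\hat p^{-1}(\xi)$. Take a Lebesgue number for this covering of the sphere. If $\alpha$ is small in terms of $\rho_0$, then each $X\cap Q$ lies within distance $\rho_0$ of a single fibre. Keep the points of that fibre which are within distance one of $Q$, and let $Y$ be the union of these sets over all $Q$. Then $X$ lies in the $\rho_0$-neighborhood of $Y$. By Proposition~\ref{prop:model}(d), every unit ball contains at most $k$ points of $Y$, with $k$ independent of $\rho_0$ and $\alpha$.

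Now set $\rho_j=10^{j-k-1}$ for $0\le j\le k+1$. This determines $\rho_0$, and hence $\alpha$. For $y\in Y$, let $j(y)$ be the largest $j$ such that $B(y,\rho_j)$ contains at least $j$ points of $Y$. Then $1\le j(y)\le k$, and maximality gives
\begin{equation}\label{eq:gap}
 Y\cap B(y,10\rho_{j(y)})\subset B(y,\rho_{j(y)}).
\end{equation}
Select a maximal disjoint subfamily of the balls $B(y,4\rho_{j(y)})$, in order of decreasing radius. Every $y'\in Y$ is within distance $8\rho_{j(y)}$ of a selected center $y$. By \eqref{eq:gap}, it lies in $B(y,\rho_{j(y)})$. Thus the corresponding balls $B(y,2\rho_{j(y)})$ cover $X$.
\end{proof}

We have $D\Pi_W=I+W\otimes\nabla_w\Theta$, where $|\nabla_w\Theta|\le C|W|$ and
\[
 \langle W,\nabla_w\Theta\rangle
 =\beta'\cdot|W|\bigl(\langle W,\hat w\rangle+|W|\bigr)\ge0.
\]
Consequently, for $\kappa\ge1$ and $|W|\le\kappa$,
\begin{equation}\label{eq:push}
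 \det D\Pi_W\ge1,\qquad |D\Pi_W|+|(D\Pi_W)^{-1}|\le C\kappa^2.
\end{equation}
For $|w|\le C$, the first derivatives in $W$ are $O(\kappa)$. For $c\le|w|\le C$, all derivatives in $(w,W)$ of order at most two are $O(\kappa^3)$.

\subsection{A radial stretching}

For $\kappa\ge1$, choose a smooth function $\eta:\R\to[1/(4\kappa),1]$ with $|\eta'|\le C$, equal to $1/(4\kappa)$ on $[1/4,\kappa]$ and to one outside $[1/8,\kappa+1]$. For $u\in\R^n$, put
\[
 \sigma_\kappa(u)=\lambda(u)u,\qquad
 \lambda(u)=\exp\int_0^{\log(1/|u|)}(1-\eta(v))\,dv.
\]
This is a diffeomorphism of $\R^n$. It is the identity outside $B$ and is linear for $|u|\le e^{-\kappa-1}$. Its tangential singular values equal $\lambda$, and its radial singular value lies in $[\lambda/(4\kappa),\lambda]$. Furthermore,
\begin{equation}\label{eq:stretch}
 1\le\lambda\le e^{\kappa+1},\qquad
 |D^2\sigma_\kappa|\le Ce^\kappa\lambda,\qquad
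 \sigma_\kappa^{-1}(\tfrac12B)\subset e^{-\kappa}B.
\end{equation}
For the last assertion, note that $|u|=e^{-\kappa}$ gives $|\sigma_\kappa(u)|=\exp(-\int_0^\kappa\eta)\ge e^{-1/2}$.

\section{Extension across one layer}\label{sec:layer}

Let $\kappa$ be a large parameter. Consider a mapping $g:\R^m\to\R^n$ with locally Lipschitz derivative, a positive function $a$ on $\R^m$, and a number $\ell>0$. We call $(g,a,\ell)$ \emph{admissible} if, almost everywhere and for all $u\in\R^m$,
\begin{equation}\label{eq:admissible}
 e^{-2\kappa}\frac a\ell\le|Dg|\le\frac a\ell,\qquad
 |Dg\,u|\ge\kappa^{-6}|Dg||u|,\qquad
 |D^2g|\le\frac{|Dg|}\ell.
\end{equation}
The next proposition extends such an immersion across a thin layer and moves most of it by a prescribed vector field. The new immersion is again admissible, so distortion will not accumulate.

\begin{proposition}\label{prop:layer}
There are constants $b,\kappa_0\ge1$, depending only on $n$, with the following property. Let $\kappa\ge\kappa_0$, let $(g,a,\ell)$ be admissible, and suppose that $a$ and $V:\R^m\to\R^n$ are locally Lipschitz with
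\begin{equation}\label{eq:data}
 |V|\le a,\qquad|\nabla a|+|DV|\le\kappa a/\ell.
\end{equation}
Put $r=\kappa^{-b}\ell$. There is a locally Lipschitz mapping $F:\R^m\times[0,3r]\to\R^n$, with $F(\cdot,0)=g$, such that:
\begin{enumerate}
\item[(i)] $|DF|^n\le\kappa^CJ_F$ almost everywhere;
\item[(ii)] $F(x,t)=g(x)+\theta(x,t)V(x)+O(a(x)/\kappa)$, where $0\le\theta\le1$;
\item[(iii)] $\theta(x,3r)=1$ outside a set $D$ which is a union of balls of radius $e^{-\kappa}r$, with at most $C$ centers in any ball of radius $r$;
\item[(iv)] $|F(x,2r)-g(x)|\ge c\kappa^{-3}a(x)$ for every $x$;
\item[(v)] if $g_+=F(\cdot,3r)$ and $\ell_+=\kappa^{-7}e^{-\kappa}r$, then $(g_+,a_+,\ell_+)$ is admissible whenever $a/\kappa\le a_+\le\kappa a$.
\end{enumerate}
\end{proposition}

\begin{proof}
After dilating the domain, we may take $r=1$ and $\ell=\kappa^b$. In this proof the constants $c,C$ do not depend on $b$. We choose $b$ large in terms of them, and then choose $\kappa_0$. Terms of size $\kappa^{C-b}$ can thus be absorbed by means of \eqref{eq:perturb}.

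Complete $Dg$ to a square matrix $A=(Dg,|Dg|\nu)$, where $\nu$ is the unit normal for which $\det A>0$. Then $|A|=|Dg|$. Write the polar decomposition as
\[
 A=|A|\,RS,
\]
where $R\in SO(n)$ and $S$ is symmetric with spectrum in $[\kappa^{-6},1]$. On symmetric matrices with spectrum in $[\kappa^{-12},1]$, the square root, the inverse and the logarithm have Lipschitz constants at most $\kappa^C$. By \eqref{eq:admissible} and \eqref{eq:data}, the functions
\[
 \log a,\quad\log|A|,\quad V/a,\quad R,\quad S^s\ \ (0\le s\le1)
\]
therefore have Lipschitz constants at most $\kappa^{C-b}$ in $x$.

Put $M_0=aR/\kappa$. Let $M$ and $W$ be the convolutions of $M_0$ and $M_0^{-1}V$, respectively, with a fixed nonnegative mollifier supported in the unit ball. Set $Q=M_0^{-1}M$. Then $|W|\le\kappa$ and
\begin{equation}\label{eq:slow}
 |Q-I|+|DQ|+|DW|+|D^2W|
 +\frac{|DM|+|D^2M|+|MW-V|}{a}\le\kappa^{C-b}.
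\end{equation}
Finally, fix a large dimensional constant $\tau_1$ such that $P(x,\tau_1)=\tau_1h(x)$. Its size is specified in Step~2.

\emph{Step 1: starting the oscillation.} For $0\le t\le1$, define
\[
 F(x,t)=g(x)+A(x)P(x,\tau_1t).
\]
The first $m$ columns of $A$ form $Dg$, so
\[
 DF=A\Bigl(D\bigl[(x,0)+P(x,\tau_1t)\bigr]+O(\kappa^{C-b})\Bigr).
\]
Proposition~\ref{prop:model}(b) and periodicity give (i) on this slab. Since $|F-g|\le C|A|\le C\kappa^{-b}a$, assertion (ii) holds with $\theta=0$.

\emph{Step 2: amplification.} Define $\gamma(x)$ by $\tau_1|A|e^\gamma=\kappa^{-3}a$. By \eqref{eq:admissible},
\begin{equation}\label{eq:gamma}
 \tfrac12b\log\kappa\le\gamma\le3\kappa.
\end{equation}
For $0\le s\le1$, put $Q_s=I+s(Q-I)$ and
\[
 L(x,s)=\tau_1|A|e^{\gamma s}RS^{1-s}Q_s,\qquad
 F(x,1+s)=g(x)+L(x,s)h(x).
\]
We have $L(x,0)=\tau_1A$ and $L(x,1)=\kappa^{-2}M$. The first identity shows that $F$ is continuous at $t=1$, and the second gives (iv). Direct calculation yields
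\begin{gather*}
 |L^{-1}A|=\tau_1^{-1}e^{-\gamma s}|Q_s^{-1}S^s|\le2/\tau_1,
 \qquad |L^{-1}D_xL|\le\kappa^{C-b},\\
 L^{-1}\partial_sL=\gamma I-Q_s^{-1}(\log S)Q_s+Q_s^{-1}(Q-I)
 =\gamma\bigl(I+O(1/b)\bigr).
\end{gather*}
In the last equality we used \eqref{eq:gamma} and $|\log S|\le6\log\kappa$. It follows that
\[
 DF=L\Bigl((Dh,h)+O(1/\tau_1+1/b+\kappa^{C-b})\Bigr)\diag(1,\ldots,1,\gamma),
\]
with an implicit constant independent of $\tau_1$. If $\tau_1$ and $b$ are large, Proposition~\ref{prop:model}(a) shows that the middle factor has positive determinant and bounded distortion. Since $|L||L^{-1}|\le C\kappa^6$ and $1\le\gamma\le3\kappa$, we obtain (i). Also $|L|\le2\kappa^{-3}a$, so (ii) again holds with $\theta=0$.

\emph{Step 3: removing the branching and translating.} Let $\tau(t)$ be the affine function with $\tau(2)=\kappa^{-2}$ and $\tau(3)=1$. For $2\le t\le3$, set
\[
 \widetilde Z(x,t)=Z(x,\tau(t)),\qquad
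 \widetilde F(x,t)=g(x)+M(x)\,\Pi_{W(x)}\bigl(\widetilde Z(x,t)\bigr).
\]
At $t=2$ we have $\widetilde Z=\kappa^{-2}h$ and $|\widetilde Z||W|\le C/\kappa$. Thus $\Theta=0$ there, and $\widetilde F$ agrees with the mapping of Step~2. By Proposition~\ref{prop:model}(a) and (c), the matrix $D\widetilde Z$ has positive determinant, with $|D\widetilde Z|\le C$ and $|(D\widetilde Z)^{-1}|\le C\kappa^2$. By \eqref{eq:admissible} and \eqref{eq:slow},
\begin{equation}\label{eq:third}
 D\widetilde F=M\bigl(D\Pi_W\,D\widetilde Z+O(\kappa^{C-b})\bigr).
\end{equation}
Together with \eqref{eq:push}, this proves (i) for $\widetilde F$. Moreover,
\begin{equation}\label{eq:displacement}
 \widetilde F=g+M\widetilde Z+\Theta MW=g+\Theta V+O(a/\kappa),
 \qquad\Theta=\Theta(\widetilde Z,W).
\end{equation}
Apply Lemma~\ref{lem:balls} to $W$. If $t=3$ and $x\notin\bigcup_i\frac12B_i$, then either $\Theta=1$ or $|W(x)|<1$. In the second case $|V(x)|\le Ca(x)/\kappa$. In both cases \eqref{eq:displacement} holds with $\Theta$ replaced by one.

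\emph{Step 4: shrinking the exceptional balls.} Let $x_i$ be the center of $B_i$. Consider the disjoint $n$-dimensional balls with centers $(x_i,3)$ and with the same radii as the $B_i$. Let $\sigma$ be the translated and rescaled copy of $\sigma_\kappa$ in each of them, and the identity elsewhere. It preserves the slab $2\le t\le3$ and the hyperplane $t=3$, and it fixes the hyperplane $t=2$ pointwise. On this slab define
\[
 F=\widetilde F\circ\sigma.
\]
The distortion increases by a factor at most $4\kappa$, so (i) holds. The mapping $\sigma$ moves points by at most one, and over such distances $g$, $V$ and $a$ change by $O(\kappa^{1-b}a)$. Hence \eqref{eq:displacement} gives (ii). By \eqref{eq:stretch}, assertion (iii) holds with $D=\bigcup_iB(x_i,e^{-\kappa})$. The bound on the number of centers follows because the $B_i$ are disjoint and have radii at least $c$.

It remains to prove (v). Put $\widetilde g=\widetilde F(\cdot,3)=g+M\,\Pi_W(p)$. Since $p$ is a fixed periodic immersion omitting zero, \eqref{eq:push} and \eqref{eq:third} show that the singular values of $D\widetilde g$ lie in $[c\kappa^{-3}a,C\kappa a]$. The second-derivative bound for $\Pi$, together with \eqref{eq:admissible} and \eqref{eq:slow}, gives $|D^2\widetilde g|\le C\kappa^2a$. Let $\lambda\in[1,e^{\kappa+1}]$ be the largest singular value of $D\sigma$ at $(x,3)$. By the chain rule and \eqref{eq:stretch}, the singular values of $Dg_+(x)$ lie in $[c\kappa^{-4}a\lambda,C\kappa a\lambda]$, and
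\[
 |D^2g_+|\le C\kappa^2a\lambda^2+C\kappa ae^\kappa\lambda
 \le C\kappa^6e^\kappa|Dg_+|.
\]
For large $\kappa$, these estimates give the last two conditions in \eqref{eq:admissible}. They also give
\[
 c\kappa^{-11}e^{-\kappa}a\le\ell_+|Dg_+|\le C\kappa^{-6}a,
\]
which implies the first condition whenever $a/\kappa\le a_+\le\kappa a$.
\end{proof}

\section{Boundary behavior}\label{sec:boundary}

\subsection{The iteration}

Fix a sufficiently large $\kappa$ and a number $\ell_0>0$. Put
\[
 \Lambda=\kappa^{b+7}e^\kappa,\qquad
 \ell_k=\Lambda^{-k}\ell_0,\qquad
 r_k=\kappa^{-b}\ell_k,\qquad
 t_k=3\sum_{i<k}r_i.
\]
The limit $t_\infty$ of $(t_k)$ satisfies $t_\infty-t_k\le6r_k$. We construct $f$ on the half-space $\mathbb H=\{t<t_\infty\}$. For $t\le0$, let
\[
 f(x,t)=c_0Z\Bigl(\frac{x}{\kappa\ell_0},\exp\frac{t}{\kappa\ell_0}\Bigr),
\]
where the dimensional constant $c_0>0$ is chosen so that $|f|\le1/2$. By Proposition~\ref{prop:model}, this mapping is nonconstant and has distortion at most $C$. For $g_0=f(\cdot,0)$, all singular values of $Dg_0$ are comparable to $(\kappa\ell_0)^{-1}$, and $|D^2g_0|\le C(\kappa\ell_0)^{-2}$. Hence $(g_0,a_0,\ell_0)$ is admissible whenever $1/16\le a_0\le1$.

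Suppose that $f$ has been defined for $t\le t_k$, and put $g_k=f(\cdot,t_k)$. In each of the two proofs below we specify $a_k$ and $V_k$ in terms of $g_k$. Proposition~\ref{prop:layer} then extends $f$ to $t_k\le t\le t_{k+1}$ and supplies a set $D_k$. By part (v), the construction continues provided that \eqref{eq:data} holds and $a_k/\kappa\le a_{k+1}\le\kappa a_k$ at every stage. The result is locally Lipschitz and $\kappa^C$-quasiregular in $\mathbb H$.

The number of the first $k$ layers in which $x$ is certain to receive the full displacement is
\[
 n_k(x)=\card\{0\le i<k:x\notin D_i\}.
\]

\begin{lemma}\label{lem:dimension}
For each fixed $C_1>0$, the set
\[
 \mathcal E=\Bigl\{x\in\R^m:\liminf_{k\to\infty}\frac{n_k(x)}k<\frac{C_1}\kappa\Bigr\}
\]
satisfies $\dimH\mathcal E\le(mC_1+C\log\kappa)/\kappa$.
\end{lemma}

\begin{proof}
A cube of side $r_i$ can be covered by $C\Lambda^m$ cubes of side $r_{i+1}$. By Proposition~\ref{prop:layer}(iii), its intersection with $D_i$ can be covered by
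\[
 C(e^{-\kappa}\Lambda)^m\le\kappa^C
\]
such cubes. Fix a cube $Q_0$ of side $r_0$, and put $\varepsilon=C_1/\kappa$. If $I\subset\{0,\ldots,k-1\}$ has at most $\varepsilon k$ elements, successive coverings show that
\[
 Q_0\cap\bigcap_{i<k,\ i\notin I}D_i
\]
is covered by $\kappa^{Ck}\Lambda^{m\varepsilon k}$ cubes of side $r_k$. There are at most $2^k$ choices of $I$. The same bound, with a larger $C$, therefore applies to $\{x\in Q_0:n_k(x)\le\varepsilon k\}$.

Every point of $\mathcal E\cap Q_0$ belongs to infinitely many of these sets. The series $\sum_k\kappa^{Ck}\Lambda^{m\varepsilon k}r_k^s$ converges if $s>m\varepsilon+C\log\kappa/\log\Lambda$, and then $\mathcal H^s(\mathcal E\cap Q_0)=0$. Since $\log\Lambda\ge\kappa$, the lemma follows.
\end{proof}

In both applications $C_1$ will depend only on $n$. Given a large $K$, we choose $\kappa$ so that the distortion bound $\kappa^C$ equals $K$. Then
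\begin{equation}\label{eq:final}
 \dimH\mathcal E\le\kappa^{-1/2}=K^{-c}.
\end{equation}

To return to the ball, we precompose with an orientation-preserving M\"obius transformation of $B$ onto $\mathbb H$. Apart from the point sent to infinity, this preserves nontangential approach and the dimension of boundary sets. A radius is mapped to an arc orthogonal to $\partial\mathbb H$. The point of this arc at distance $\delta$ from $\partial\mathbb H$ lies within a constant multiple of $\delta^2$ of the vertical line with the same endpoint. By the interior H\"older estimate for bounded quasiregular mappings~\cite[Section~III.1]{Rickman}, applied in balls of radius $\delta/2$, a limit exists along the arc exactly when it exists along the line. It thus suffices to work in $\mathbb H$, with vertical limits in place of radial ones.

\subsection{Divergence}

To prevent convergence, we push the values toward the center of the target ball by an amount proportional to their distance from its boundary.

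\begin{proof}[Proof of Theorem~\ref{thm:fatou}]
Take $\ell_0=1$ and
\[
 d_k=1-|g_k|,\qquad a_k=d_k/4,\qquad V_k=-a_kg_k.
\]
Then $1/8\le a_0\le1/4$. Suppose that $d_k>0$ and that $(g_k,a_k,\ell_k)$ is admissible. Condition \eqref{eq:data} follows from $|Dg_k|\le a_k/\ell_k$. By Proposition~\ref{prop:layer}(ii),
\[
 |f(x,t)-g_k(x)|\le2a_k(x)=d_k(x)/2\qquad(t_k\le t\le t_{k+1}).
\]
Hence $|f|<1$ on the new layer and $1/2\le a_{k+1}/a_k\le3/2$. The iteration therefore produces a $K$-quasiregular mapping $f:\mathbb H\to B$.

Writing $\theta_k(x)$ for the value of $\theta$ at the end of the $k$th layer, we have
\[
 g_{k+1}=(1-\theta_ka_k)g_k+O(a_k/\kappa),
\]
and consequently
\begin{equation}\label{eq:distance}
 d_{k+1}\ge d_k\bigl(1+\tfrac14\theta_k|g_k|-C/\kappa\bigr).
\end{equation}
Suppose that $f(x,t)$ converges as $t\uparrow t_\infty$. Proposition~\ref{prop:layer}(iv) gives
\[
 c\kappa^{-3}a_k(x)\le|f(x,t_k+2r_k)-f(x,t_k)|\longrightarrow0.
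\]
Thus $d_k(x)\to0$, and $|g_k(x)|\ge1/2$ for all large $k$. For these $k$, \eqref{eq:distance} shows that $d_{k+1}(x)/d_k(x)$ is always at least $1-C/\kappa$, and is at least $11/10$ when $x\notin D_k$. Since $d_k\le1$, taking logarithms and summing gives
\[
 \limsup_{k\to\infty}\frac{n_k(x)}k\le\frac C\kappa.
\]
So $x\in\mathcal E$ if $C_1$ is a sufficiently large dimensional constant. The theorem follows from \eqref{eq:final}.
\end{proof}

\subsection{Prescribed boundary values}

We now push toward $\varphi$. The quantity that decreases is the error divided by the distance to the boundary of the target.

\begin{proof}[Proof of Theorem~\ref{thm:values}]
After multiplying by a positive constant, we may assume that $|\varphi|\le1/2$. Transferred to $\partial\mathbb H=\R^m$, the mapping $\varphi$ is still Lipschitz. Choose $\ell_0$ so that $|D\varphi|\le1/\ell_0$, and set
\[
 d_k=1-|g_k|,\qquad
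 \rho_k=|g_k-\varphi|+2^{-k},\qquad
 a_k=\frac{d_k\rho_k}8,\qquad
 V_k=\frac{d_k}8(\varphi-g_k).
\]
Then $1/16\le a_0\le1$. Suppose that $d_k>0$ and that $(g_k,a_k,\ell_k)$ is admissible. Since $\rho_k\le5/2$ and $\ell_k\le2^{-k}\ell_0$, we have
\[
 |\nabla d_k|\le d_k/\ell_k,\qquad|D(g_k-\varphi)|\le2\rho_k/\ell_k.
\]
These estimates imply \eqref{eq:data}. On the new layer,
\begin{equation}\label{eq:step}
 |f(x,t)-g_k(x)|\le\tfrac32a_k(x)\le\tfrac12\min\{d_k(x),\rho_k(x)\}.
\end{equation}
It follows that $|f|<1$ there, and that both $d_{k+1}/d_k$ and $\rho_{k+1}/\rho_k$ lie in $[1/4,3/2]$. The iteration again produces a nonconstant $K$-quasiregular mapping $f:\mathbb H\to B$.

Put $s=\theta_kd_k/8\le1/8$. Then $g_{k+1}=(1-s)g_k+s\varphi+O(a_k/\kappa)$, so
\[
 \rho_{k+1}\le(1-s+C/\kappa)\rho_k,\qquad
 d_{k+1}\ge\bigl(1-s+\theta_k/16-C/\kappa\bigr)d_k.
\]
The ratio $\rho_k/d_k$ is therefore multiplied at each step by at most $1+C/\kappa$, and by at most $19/20$ outside $D_k$. If $C_1$ is large enough, it tends to zero at every $x\notin\mathcal E$. At such a point, $g_k(x)\to\varphi(x)$ and $a_k(x)\to0$.

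Fix $x\notin\mathcal E$ and an aperture $A>0$. If $|x'-x|\le A(t_\infty-t)$ and $t_k\le t\le t_{k+1}$, then $|x'-x|\le6Ar_k$. Since $|\nabla\log a_k|\le1/r_k$, we have $a_k\le e^{6A}a_k(x)$ on the segment from $x$ to $x'$. Using $|Dg_k|\le a_k/r_k$ and \eqref{eq:step}, we obtain
\[
 |f(x',t)-g_k(x)|\le(6A+2)e^{6A}a_k(x).
\]
Thus $f$ has nontangential limit $\varphi(x)$ at $(x,t_\infty)$. We conclude by \eqref{eq:final}.
\end{proof}

\subsection{Further questions}

The exponent $c(n)$ produced by the proof is small, and we have not tried to optimize it. One may ask for the best rate in each theorem as $K\to\infty$. Theorem~\ref{thm:fatou} concerns the size of the Fatou set; it does not decide the separate question, recorded in~\cite{DPT,Martin}, whether that set can be empty.

\appendix

\section{A Zorich map and the removal of its branch set}\label{app:zorich}

We prove Proposition~\ref{prop:model} by adding one periodic variable at a time. Each step uses a branched double cover built from the sine function. For $u,v\in\C=\R^2$, write $[u,v]=\im(\bar uv)$ for their determinant. If $z=x+i\tau$, then
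\begin{equation}\label{eq:sine}
 [i\cos z,i\sin z]=\tfrac12\sinh2\tau.
\end{equation}

\subsection{Planar mappings}

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which is one on $[0,1]$ and zero on $[2,\infty)$. We use a small constant $\lambda_0>0$, a small constant $\delta>0$, and a large constant $T$, chosen in this order.

Let $\Gamma$ be a radial homeomorphism of $\C$ which is a smooth diffeomorphism off the origin, is the identity for $|v|\ge\delta$, and equals a positive multiple of $v/|v|^{1/2}$ near zero. Near zero, $\Gamma(w^2)$ is then a multiple of the winding map $w^2/|w|$. This standard correction makes a simple critical point locally BLD; Fletcher~\cite{Fletcher} uses a similar one to form products with the identity.

For $0\le\mu\le1/\lambda_0$, consider $F_\mu(z)=i\sin z+\mu z$. Its critical points are
\[
 z_\mu=\pm\bigl(\pi/2-i\operatorname{arsinh}\mu\bigr)\pmod{2\pi}.
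\]
They are simple, since $\sin^2z_\mu=1+\mu^2$. In a disk of fixed radius at most one about each of them, $F_\mu=F_\mu(z_\mu)+w^2$, where $w$ is a conformal coordinate depending smoothly on $\mu$. In this disk replace $F_\mu$ by $F_\mu(z_\mu)+\Gamma(w^2)$. For small $\delta$ nothing changes near the edge of the disk. Denote the resulting mapping by $\psi_\mu$, and put $\psi=\psi_0$.

The function $\psi_\mu(z)$ is locally Lipschitz in $(\mu,z)$, and $\psi_\mu(z)-\mu z$ is periodic. Its Jacobian in $z$ is bounded below on each horizontal strip, uniformly in $\mu$. The mapping $\psi$ is obtained from $i\sin z$ by applying $\Gamma$ about the two critical values $\pm i$, because these values have only critical preimages.

\subsection{Adding one variable}

Choose a smooth even convex function $q\ge0$ which vanishes exactly on $[-T,T]$ and has $q(T+1)=1$. For $j\ge0$, let $N(Y)$ be the norm on $\R^{j+1}$ whose unit ball is
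\[
 \{Y=(y,s)\in\R^j\times\R:|y|^2+q(s)\le1\}.
\]
It is smooth off the origin. Put $\tau=s/N$, so that $|\tau|\le T+1$. Where $|\tau|\le T$, we have $N=|y|$. The derivative $N_s$ vanishes there and has the sign of $\tau$ elsewhere. The triangle inequality gives $|N_s|\le1/(T+1)$. In particular, $0\le\tau N_s\le1$.

We identify $(Y,x)\in\R^{j+1}\times\R$ with $(y,x,s)\in\R^j\times\C$. Given a family $G(z,\nu)$ of planar mappings, with $z=x+i\tau$, the mapping
\begin{equation}\label{eq:form}
 (y,x,s)\longmapsto\bigl(y,G(x+is/N,N)\bigr)
\end{equation}
has Jacobian
\begin{equation}\label{eq:jacobian}
 \frac{1-\tau N_s}{N}[G_x,G_\tau]+N_s[G_x,G_\nu].
\end{equation}
Suppose that $G$ is locally Lipschitz, and smooth for $|\tau|\ge T$. The nonnegative coefficients $1-\tau N_s$ and $|N_s|$ do not vanish simultaneously. Hence \eqref{eq:form} is locally BLD provided that, locally uniformly,
\begin{equation}\label{eq:criterion}
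 [G_x,G_\tau]\ge c\quad(|\tau|\le T+1),\qquad
 \operatorname{sgn}(\tau)[G_x,G_\nu]\ge c\quad(T\le|\tau|\le T+1).
\end{equation}
By \eqref{eq:sine}, this applies to $G=\nu\psi$. Thus
\[
 H_j(Y,x)=\bigl(y,N\psi(x+is/N)\bigr),\qquad Y\ne0,
\]
is locally BLD. It is periodic in $x$ and positively homogeneous of degree one in $Y$. It omits zero, because $y=0$ forces $|\tau|=T+1$.

The first modification joins $H_j$ to the identity.

\begin{lemma}\label{lem:open}
There is a locally BLD mapping $\Phi_j$ of $\R^{j+2}$ such that $\Phi_j(Y,x)-(0,x,0)$ is periodic in $x$ and equals $H_j(Y,x)$ for large $N(Y)$, while $\Phi_j$ is the identity for $N(Y)\le1/T$.
\end{lemma}

\begin{proof}
We leave $y$ unchanged and define the last two coordinates. For $N\le2/T$, take
\[
 z+i\lambda_0\bigl(1-\chi(TN)\bigr)\sin z,\qquad z=x+is.
\]
Here $|s|\le4$ and $|\partial_s(TN)|\le1$. The Jacobian is therefore at least $1/2$ if $\lambda_0$ is a sufficiently small absolute constant. We also require $\operatorname{arsinh}(1/\lambda_0)>6$. At $N=2/T$, the displayed expression then equals $\lambda_0\psi_{1/\lambda_0}(x+is)$. We use the latter formula for $2/T\le N\le1$.

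For $N\ge1$, use \eqref{eq:form} with
\[
 G(z,\nu)=(1-\lambda\mu)x+\lambda\psi_\mu(z),\qquad
 \lambda=\lambda_0\nu,\qquad\mu=\frac{\chi(\lambda/\lambda_1)}\lambda,
\]
where $\lambda_1\ge1$ is to be chosen. The definitions agree at $N=1$. If $T>\operatorname{arsinh}(1/\lambda_0)+1$, then for $T\le|\tau|\le T+1$ we have
\[
 G=x+i\chi(\lambda/\lambda_1)\tau+i\lambda\sin z.
\]
By \eqref{eq:sine},
\[
 [G_x,G_\lambda]=\tfrac12\lambda\sinh2\tau+O(Te^T+T/\lambda_0),
\]
uniformly in $\lambda_1$. The second condition in \eqref{eq:criterion} follows once $T$ is large in terms of $\lambda_0$.

For $\lambda\le\lambda_1$, we have $G=\lambda\psi_\mu$, and the first condition is clear. For $\lambda\ge\lambda_1$, the $z$-derivatives of $G/\lambda$ and $\psi_\mu$ differ by at most $1/\lambda_1$. Choosing $\lambda_1$ large gives the first condition in this range too. Finally, $G=x+\lambda\psi$ for $\lambda\ge2\lambda_1$.

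It remains to change the coefficient $\lambda=\lambda_0\nu$ to $\nu$ for large $\nu$. The verification above uses only that $\lambda(1)=\lambda_0$ and $d\lambda/d\nu>0$. We may therefore take for $\lambda(\nu)$ any smooth function with these properties which equals $\nu$ for large $\nu$. This gives the required mapping.
\end{proof}

The second modification removes the branching. The two branch components of $H_j$ in a period are joined to each other, and the mapping is continued beyond the junction.

\begin{lemma}\label{lem:close}
For every $\nu_0>0$ there is a locally BLD mapping $\widehat H_j(Y,x)$, defined for $Y\ne0$ and periodic in $x$, which omits zero, equals $H_j$ for $N\le\nu_0$, and is smooth for $N>2\nu_0$.
\end{lemma}

\begin{proof}
The mapping $H_0$ is already smooth, so let $j\ge1$. By homogeneity, we may take $\nu_0=1$. In the shell $1\le N\le e^\varepsilon$, where $0<\varepsilon<1/4$, write
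\[
 Y=e^t(\omega,\tau),\qquad N(\omega,\tau)=1,\qquad0\le t\le\varepsilon.
\]
Choose a smooth function $\vartheta(\tau,t)\in[0,2/3]$ with $\vartheta_t\ge0$. We require $\vartheta=0$ when $|\tau|\ge1$ or $t\le\varepsilon/4$, and $\vartheta(0,t)=2/3$ when $t\ge\varepsilon/2$. Put
\begin{gather*}
 R_0=\Bigl(1-\frac t{\cosh^2\tau}\Bigr)^{1/2},\qquad
 u_1=(R_0-\vartheta)\sin x,\qquad
 u_2=\vartheta+(R_0-\vartheta)\cos x,\\
 \zeta=u_1\cosh\tau+iu_2\sinh\tau,\qquad
 \rho=(1-u_1^2-u_2^2)\cosh^2\tau,
\end{gather*}
and define the smooth mapping
\[
 U(Y,x)=e^\rho(\omega,i\zeta).
\]
We have $R_0>\vartheta$ and $u_1^2+u_2^2\le R_0^2$, so $\rho\ge t\ge0$. Where $\vartheta=0$, we have $\rho=t$ and $\zeta=R_0\sin z$. In particular $U$ omits zero, and $U=(\omega,i\sin z)$ at $t=0$.

We first locate the singular points of $U$. For $|\tau|\ge T$, it has the form \eqref{eq:form} with $G=i\nu R_0\sin z$ and $t=\log\nu$. At $\nu=1$,
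\[
 G=i\sin z,\qquad G_\nu=\Bigl(1-\frac1{2\cosh^2\tau}\Bigr)i\sin z.
\]
Thus \eqref{eq:jacobian} is positive at $t=0$. We fix $\varepsilon$ so small that it remains positive throughout this part of the shell. This choice does not involve $\vartheta$.

For $|\tau|\le T$, we have $|\omega|=1$. The mapping $(\omega,\zeta,\rho)\mapsto e^\rho(\omega,i\zeta)$ is a diffeomorphism of $S^{j-1}\times\C\times\R$ onto $(\R^j\setminus\{0\})\times\C$. It is therefore enough to study $(x,\tau,t)\mapsto(\zeta,\rho)$. Since
\[
 \det\frac{\partial(u_1,u_2)}{\partial(x,t)}
 =(R_0-\vartheta)\bigl(\partial_tR_0-\vartheta_t(1-\cos x)\bigr)<0,
\]
the functions
\[
 \xi=u_1\cosh\tau\in\R,\qquad w=u_2+i\sinh\tau\in\C
\]
are local coordinates in the source. Expanding the definitions gives
\begin{equation}\label{eq:square}
 \re\zeta=\xi,\qquad1-\rho-|\zeta|^2+2i\im\zeta=w^2.
\end{equation}
The left-hand sides are global smooth coordinates on the space of $(\zeta,\rho)$. In these coordinates our mapping is $(\xi,w)\mapsto(\xi,w^2)$. Hence $U$ is a local diffeomorphism outside the set $\{w=0\}$. This set has codimension two in the connected domain of $U$, so its complement is connected, and the Jacobian is positive there. For $t\ge\varepsilon/2$ there are no singular points: if $\tau=0$, then $u_2\ge2\vartheta-R_0\ge1/3$.

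Next we make $U$ locally BLD. By \eqref{eq:square}, the singular values lie on the arc
\[
 \Sigma=\{(\zeta,\rho)=(u,1-u^2):-1\le u\le1\}
\]
in the half-space $\rho\ge0$, and the preimage of $\Sigma$ is exactly $\{w=0\}$. A neighborhood of $\Sigma$ in this half-space has smooth coordinates $(u,v)$, with $-1\le u\le1$ and $v\in\C$, $|v|<1/2$, given by
\[
 \zeta=(1+\re v)u+i\im v,\qquad\rho=(1+\re v)(1-u^2).
\]
Postcompose $(\zeta,\rho)$ with $(u,v)\mapsto(u,\Gamma(v))$, extended by the identity. For small $\delta$, this changes $U$ only where $|w|<1$, and hence only where $|\tau|<1$. The new mapping still omits zero, and it is smooth with positive Jacobian off $\{w=0\}$.

Near $w=0$, the pair $(u,v)$ is the image of $(\xi,w^2)$ under a smooth diffeomorphism which preserves the axis. Thus $|v|$ is comparable to $|w|^2$, while $|Dv|\le C|w|$ and $|Du|\le C$. Now $|D\Gamma(v)|\le C/|w|$, and $J_\Gamma(v)$ is comparable to $|w|^{-2}$. The Jacobian of the original mapping is comparable to $|w|^2$. The corrected mapping therefore has bounded derivative and Jacobian bounded below near $w=0$, so it is locally BLD.

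The plane $\rho=0$ meets the coordinate neighborhood in the disks $u=\pm1$, where $\zeta=1+v$ or $\zeta=-1-\bar v$. The correction there is exactly the one that defines $\psi$. Consequently the corrected mapping equals $H_j$ at $t=0$.

Finally, choose an increasing diffeomorphism $t(N)$ of $[1,\infty)$ onto $[0,\varepsilon)$ with $t(2)>\varepsilon/2$. For $N\ge1$, let $\widehat H_j(Y,x)$ be the corrected mapping evaluated at $(e^{t(N)}Y/N,x)$. For $N\le1$, let $\widehat H_j=H_j$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We construct mappings $h_j,P_j,Z_j$, with $j$ periodic variables and values in $\R^{j+1}$, which satisfy (a)--(c). For $j=0$, take $h_0=1$ and $P_0(t)=Z_0(t)=t$. Suppose that they have been constructed for some $j<m$. Let $R$ be large, and let
\[
 \Delta=\diag(1,\ldots,1,R^{-1},1)
\]
act on $\R^{j+2}$. For $x\in\R^j$ and $x'\in\R$, define
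\begin{align*}
 h_{j+1}(x,x')&=\Delta H_j(h_j(x),x'),\\
 P_{j+1}(x,x',t)&=R\Delta\bigl(\Phi_j(P_j(x,t)/R,x')-(0,x',0)\bigr),\\
 Z_{j+1}(x,x',t)&=\Delta\widehat H_j(Z_j(x,t),x').
\end{align*}
In the last line, take $2\nu_0<\min_xN(Z_j(x,1))$ in Lemma~\ref{lem:close}. Properties (a) and (c) follow by composition and by the homogeneity of $H_j$. The formulas for small and large $t$ in (b) follow from Lemma~\ref{lem:open}.

It remains to check that
\begin{equation}\label{eq:induction}
 (x,x',0)+P_{j+1}=R\Delta\bigl((x/R,0,0)+\Phi_j(P_j/R,x')\bigr)
\end{equation}
is locally BLD. Since $|P_j(x,t)|\le Ct$, there is $c_1>0$, independent of $R$, such that $N(P_j/R)\le1/T$ for $t\le c_1R$. In this range \eqref{eq:induction} is the product of $(x,0)+P_j$ with the identity in $x'$, and the induction hypothesis applies.

For large $R$ and $t'=t/R\ge c_1$, we have $P_j/R=t'h_j$. The mapping
\[
 \Xi(x,x',t')=\Phi_j(t'h_j(x),x')
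\]
is locally BLD, is independent of $R$, and has periodic derivative. For large $t'$ it equals $(0,x',0)+t'\widetilde h$, where $\widetilde h=H_j(h_j,x')$. In that range,
\[
 D\Xi=\bigl((D\widetilde h,\widetilde h)+O(1/t')\bigr)\diag(t',\ldots,t',1).
\]
Hence $|(D\Xi)^{-1}|$ is bounded on the whole set $t'\ge c_1$. By \eqref{eq:perturb}, adding $(x/R,0,0)$ leaves $\Xi$ locally BLD when $R$ is sufficiently large. This completes the induction and proves (a)--(c) for $j=m$.

For (d), we use the following consequence of Tougeron's theorem on finite mappings. If $X$ and $Y$ are closed smooth manifolds of the same dimension, then the smooth mappings $X\to Y$ whose fibres have bounded cardinality are dense in $C^\infty(X,Y)$. Indeed, the mappings whose local algebras are all finite-dimensional are dense, and each of them is locally boundedly finite-to-one; see~\cite[Chapter~VII, Section~2]{GG}.

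Put $p_0=Z_m(\cdot,1)$, and choose such a mapping $\hat p$ from the torus to $\partial B$, close to $p_0/|p_0|$ in $C^1$. Let $\chi_1(t)$ be a smooth function with $\chi_1(1)=1$, supported in a small interval on which $Z_m$ is smooth. If the approximation is close enough, then
\[
 Z(x,t)=Z_m(x,t)+\chi_1(t)\bigl(|p_0(x)|\hat p(x)-p_0(x)\bigr)
\]
omits zero and satisfies (c), by \eqref{eq:perturb}. Since $Z(\cdot,1)/|Z(\cdot,1)|=\hat p$, it also satisfies (d). We take $h=h_m$ and $P=P_m$.
\end{proof}

\end{document}
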